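\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Qe}{Q_{\mathrm{eff}}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Getting ``all'' from ``something'':\\ sharp phase transitions for every efficient algorithm}
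\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the rigidity behind the ``all-or-nothing'' phenomenon also governs polynomial-time estimation. For discrete channels with a Gaussian design, an i.i.d.\ signal and any positive amount of noise, the best overlap an efficient algorithm can achieve is always a fixed point of state evolution. In a hard phase with three fixed points, either approximate message passing is optimal among all efficient algorithms, or an arbitrarily small fraction of extra samples lets an efficient algorithm reach the top fixed point with non-vanishing probability. We prove the corresponding fixed point theorem for belief propagation on sparse random factor graphs, including noiseless channels and the stochastic block model. For noiseless Bernoulli group testing at every polynomial sparsity, we turn any algorithm that finds a constant fraction of the infected individuals into one that finds almost all of them, using an arbitrarily small fraction of extra tests.

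These results use no hardness conjecture and place no restriction on the form of the algorithm: each is a reduction from a problem to itself. The main tool is a cavity method in which the posterior is replaced by its best efficiently computable approximation.
\end{abstract}

\tableofcontents

\section{Introduction}

In many high-dimensional inference problems the optimal error does not decrease gradually with the sample size. It jumps. The extreme case is the \emph{all-or-nothing} phenomenon, in which the error falls from trivial to zero at a single threshold \cite{RXZ}. Niles-Weed and Zadik \cite{NWZ} established this for a large class of discrete channels.

Such theorems describe the Bayes estimator, and known efficient algorithms often need many more samples. Statistical physics predicts a rigid picture for efficient algorithms too \cite{DKMZ,ZK}. Each model has a recursion, called state evolution or density evolution, which may have several fixed points. Message passing reaches the lowest one. In a \emph{hard phase} the Bayes estimator sits at a higher one, and no efficient algorithm is believed to improve on message passing at all.

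Two examples are central in this literature.
\begin{itemize}
\item The planted Gaussian perceptron, where we observe the signs of Gaussian linear measurements of a vector $\theta$. For $\theta\in\{\pm1\}^N$ and no noise, the predicted hard phase is roughly $1.25N<n<1.49N$ samples \cite{BKMMZ}. Could an efficient algorithm beat message passing there by one percent, while staying far from the Bayes estimator?
\item Bernoulli group testing, with $k$ infected individuals among $N$. Exhaustive search needs $k\log(N/k)/\log 2$ tests, and the best known efficient decoder needs $k\log(N/k)/(\log 2)^2$ \cite{AJS,SC}. Between the two, could an efficient decoder find half of the infected individuals, although none can find nearly all?
\end{itemize}
Proving that a hard phase is hard would require superpolynomial lower bounds that are out of reach. The questions above are different, since they ask only whether \emph{partial} progress is possible. We show that questions of this kind can be settled unconditionally.

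\subsection{Contribution}

Our main result is that any estimator can be ``rounded up'' to the next fixed point by a polynomial-time procedure that uses the estimator as a subroutine. We prove this in two settings, and prove an all-or-nothing version in a third.
\begin{itemize}
\item For \emph{discrete channels with Gaussian design}, with any finitely supported prior and any positive noise level, \textbf{the optimal efficient overlap is a fixed point of state evolution} (Theorem~\ref{thm:main}, Corollary~\ref{cor:fix}). A coarse hardness assumption, that the top fixed point is out of reach, therefore implies the exact optimality of message passing (Corollary~\ref{cor:hard}). For sparse signals we obtain an all-or-nothing law for efficient algorithms (Corollary~\ref{cor:sparse}).
\item For \emph{sparse random factor graphs}, noiseless or not, any estimator can be raised to the accuracy of the next fixed point of belief propagation (Theorem~\ref{thm:graph}).
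\item For \emph{noiseless Bernoulli group testing} with $k=N^{\kappa+o(1)}$, for every $\kappa\in(0,1)$, \textbf{efficient weak recovery implies efficient almost-exact recovery} with essentially the same number of tests (Theorem~\ref{thm:gt}).
\end{itemize}
We do not determine which fixed point is the efficient optimum. Theorem~\ref{thm:main} needs positive noise, so it does not cover the exactly noiseless perceptron. The running times in Theorems~\ref{thm:main} and~\ref{thm:graph} are polynomials whose degree depends on the estimator and on the target accuracy, and our proof gives no bound on that degree.

\subsection{Comparison with previous work}

\paragraph{All-or-nothing} The transitions in \cite{RXZ,NWZ,LBM} concern unlimited computation. An algorithmic all-or-nothing transition was found in \cite{BMR,RXZ2} for one algorithm, approximate message passing (AMP). To our knowledge, none was known for the class of all efficient algorithms in these models.

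\paragraph{Optimality of message passing} AMP is optimal among first-order methods \cite{CMW} and, in rank-one matrix estimation, among polynomials of constant degree \cite{MW}. Lower bounds for polynomials of growing degree appear in \cite{SW,TWZ}, and \cite{DHSS,Li} derive hardness of recovery from versions of the low-degree conjecture. Our results are not lower bounds, but they apply to every algorithm. They also differ from warm-start results such as \cite{MNS}, which improve an estimator by running message passing from it. Our reduction works even where message passing would make the estimator worse.

\paragraph{Hardness amplification} Deriving strong hardness from weak hardness is a classical theme in complexity theory. For planted problems see \cite{App,HS}. Closest in spirit is the work of Nagda and Raghavendra \cite{NR}, who deduce the optimal distinguishing advantage for planted clique from the planted clique hypothesis. Our efficient conditional expectation is a Hilbert space form of the regularity and simulation lemmas of \cite{TTV,JP} and of multicalibration \cite{HKRR}.

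\paragraph{The cavity method} For the true posterior, fixed point theorems are known in various forms \cite{Mon,BKMMZ,DM}. We follow the usual cavity strategy, including the idea of revealing a few coordinates to remove correlations \cite{Mon,CKPZ}. What is new is that each step can be carried out using only efficiently computable functions of the data.

\paragraph{Bernoulli group testing} The computational gap is Open Problem~3 of \cite{AJS}. Low-degree evidence for it, through a detection problem, is given in \cite{CGHWZ}. Our proof borrows the use of reverse hypercontractivity from strong converses in information theory \cite{LHV}, and the entropy proof of Chang's inequality from \cite{IMR}.

\section{Main Results}

\subsection{General framework: discrete channels}

\paragraph{The family of models} The signal $\theta\in\RR^N$ has i.i.d.\ entries from a non-degenerate, finitely supported law $P_0$ with second moment one. We observe $n$ samples $(X_a,Y_a)$, where
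\[
Y_a=g(Z_a+\tau\xi_a),\qquad Z_a=\ip{X_a,\theta}/\sqrt N .
\]
The vectors $X_a\sim N(0,I_N)$ and the noise variables $\xi_a\sim N(0,1)$ are independent of each other and of $\theta$. We fix $\tau>0$ and a Borel map $g$ from $\RR$ to a finite set $\cY$. We assume $|\cY|\ge2$ and that every $g^{-1}(y)$ has positive measure. We let $N\to\infty$ with $n/N\to\alpha\in(0,\infty)$. The \emph{overlap} of $u\in\RR^N$ is
\[
\ov(u)=\frac{\ip{u,\theta}^2}{N\|u\|^2},\qquad \ov(0)=0 .
\]
The best multiple of $u$ has squared error $1-\ov(u)+o(1)$ per coordinate.

\paragraph{State evolution} Let $\theta_0\sim P_0$ and let $G,G',\xi_0$ be standard Gaussians, all independent. For $\lambda\ge0$ and $Q\in[0,1]$, put
\[
\Phi(\lambda)=\E\Big[\E[\theta_0\mid \sqrt\lambda\,\theta_0+G]^2\Big],\qquad
\Psi(Q)=\frac1{\tau^2}\,\E\Big[\E\big[\xi_0\mid \sqrt Q\,G,\ Y\big]^2\Big],
\]
where $Y=g(\sqrt Q\,G+\sqrt{1-Q}\,G'+\tau\xi_0)$. The state evolution of AMP is the map $T_\alpha(Q)=\Phi(\alpha\Psi(Q))$ \cite{BKMMZ}. It is continuous and non-decreasing on $[0,1]$ (Lemma~\ref{lem:scalar}), so its set of fixed points $\Fix(\alpha)$ is compact and non-empty. We write
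\[
\lceil v\rceil_\alpha=\min\{Q\in\Fix(\alpha):Q\ge v\},\qquad \min\emptyset=+\infty .
\]

\paragraph{Estimators and reductions} An \emph{estimator} $A$ is an arbitrary randomized function of the data. We assume only that it reads real inputs to polynomially many binary digits and that its output has polynomial length. We also write $A$ for its output. A \emph{reduction} is a randomized polynomial-time algorithm that may call $A$ on inputs of its choice. We call an estimator \emph{efficient} if it is computed by randomized circuits of polynomial size. A reduction applied to an efficient estimator is efficient. Uniform polynomial time, quantum polynomial time and subexponential time are preserved in the same way.

\subsection{Main result: How an estimator rounds up to a fixed point}

\begin{theorem}\label{thm:main}
Let $A$ be any estimator that uses $n$ samples, and let $\ep>0$. There is a reduction $A^*$, using the same samples and $\lceil\log N\rceil$ more, such that for all large $N$, with probability at least $1-\ep$,
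\[
\ov(A^*)\ \ge\ \lceil \ov(A)-\ep\rceil_\alpha-\ep .
\]
\end{theorem}

Let $\Qe(\alpha)$ be the supremum of all $v$ for which some efficient estimator, with $n/N\to\alpha$, satisfies $\limsup_N\PP(\ov(A)\ge v)>0$.

\begin{corollary}\label{cor:fix}
For every $\alpha>0$ we have $\Qe(\alpha)\in\Fix(\alpha)$.
\end{corollary}

Here is the idea. An estimate with overlap $Q$ lets us denoise one more coordinate to overlap $T_\alpha(Q)$. So it is natural that the best efficient overlap satisfies $Q\ge T_\alpha(Q)$. The content of the theorem is the opposite inequality.

To see why it holds, erase column $i$ of the design. That column is informative about $\theta_i$ only through its correlation with the hidden noise vector $\xi$. An estimator that predicts $\theta_i$ well must therefore know something about $\xi$. We can extract this knowledge by running the estimator on many simulated columns and recording how its answer responds. In the same way, its response to simulated rows turns knowledge about $\xi$ into knowledge about $\theta$. If the best efficient estimator did better than $T_\alpha(Q)$, these two steps would produce an efficient estimator with overlap above $Q$, which is a contradiction.

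The obstacle is that the response may be highly nonlinear. Its Hermite coefficient of degree $d$ carries information about $d$-tuples of hidden coordinates, and such information need not come from single coordinates. We show that, after a constant number of bits has been guessed, it does: to every efficient test, the hidden coordinates look conditionally independent (Lemma~\ref{lem:ind}). The extra samples serve only to select the right guess.

\subsection{The case of sparse graphs}

Let $\sigma\in\Omega^N$ have i.i.d.\ entries with law $P_0$ on a finite set $\Omega$. Fix $r\ge2$ and functions $\psi_y:\Omega^r\to[0,\infty)$, for $y$ in a finite set $\cY$. For each $y$ and each tuple $(i_1,\dots,i_r)$ of distinct indices, we independently observe a Poisson number of copies of the constraint $(y,i_1,\dots,i_r)$, with mean $\psi_y(\sigma_{i_1},\dots,\sigma_{i_r})/N^{r-1}$.

The choice $\psi_y=\alpha\one\{g=y\}$ gives about $\alpha N$ uses of a noiseless channel $g:\Omega^r\to\cY$. This includes group testing at constant prevalence with pools of size $r$. Planted constraint satisfaction problems also have the above form. The case $r=2$ with one label is the general stochastic block model, in its multigraph form.

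Let $\Delta_\Omega$ be the simplex of laws on $\Omega$. For $l\le r$ and $\boldsymbol\mu\in\Delta_\Omega^{r-1}$, let $\psi_{y,l}(s,\boldsymbol\mu)$ be the mean of $\psi_y$ when argument $l$ equals $s$ and the others are independent with laws $\boldsymbol\mu$. Given a law $\pi$ on $\Delta_\Omega$, draw $s\sim P_0$ and observe, for each $(y,l)$, a Poisson process with intensity $\psi_{y,l}(s,\boldsymbol\mu)\,\pi^{\otimes(r-1)}(d\boldsymbol\mu)$. Let $T\pi$ be the law of the posterior of $s$. This is the density evolution of belief propagation. Put
\[
\acc(\pi)=\int\max_s\mu(s)\,\pi(d\mu),\qquad
\lceil v\rceil_T=\min\{\acc(\pi):T\pi=\pi,\ \acc(\pi)\ge v\}.
\]
Let $\agr(u)$ be the fraction of coordinates at which $u\in\Omega^N$ agrees with $\sigma$.

\begin{theorem}\label{thm:graph}
Let $A$ be any estimator of $\sigma$, and let $\ep>0$. There is a reduction that outputs a list of bounded length such that, for all large $N$, with probability at least $1-\ep$, some $u$ in the list satisfies
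\[
\agr(u)\ \ge\ \lceil\agr(A)-\ep\rceil_T-\ep .
\]
\end{theorem}

A list is needed in general, because the model may be symmetric under permutations of $\Omega$. Agreement up to permutations is handled by applying the theorem to each relabelling of $A$.

\section{Applications}

\subsection{Application 1: Nonadaptive Bernoulli group testing}

\paragraph{The Model} The infected set $S$ is a uniform $k$-subset of $[N]$, where $k=N^{\kappa+o(1)}$ and $\kappa\in(0,1)$. Each test contains each individual independently with probability $\nu/k$, and is positive exactly when it meets $S$. As in \cite{NWZ}, we choose $\nu$ so that $(1-\nu/k)^k=q$, for a fixed rational $q\in(0,1)$.

This model is both noiseless and of sublinear sparsity, and it needs a separate proof. That proof again runs the estimator on simulated data, but the reduction is now explicit.

\begin{theorem}\label{thm:gt}
Let $A$ be any estimator that uses $n$ tests and outputs at most $kN^{o(1)}$ individuals. For all $\gamma,\ep\in(0,1)$ there is a reduction $A^*$, using $n+\lfloor\ep k\log(N/k)\rfloor$ tests, such that for all large $N$,
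\[
\PP\big(|A^*\triangle S|\le\ep k\big)\ \ge\ \PP\big(|A\cap S|\ge\gamma k\big)-\ep .
\]
\end{theorem}

The hypothesis covers the failure of ``nothing'' in the sense of \cite{NWZ}. If a unit vector $u$ has inner product at least $\gamma$ with $\one_S/\sqrt k$, then $\{i:u_i\ge\gamma/(2\sqrt k)\}$ has at most $4k/\gamma^2$ elements, and at least $\gamma^2k/4$ of them are infected. So wherever the computational threshold of Bernoulli group testing lies, the transition there is all-or-nothing.

\subsection{Application 2: Gaussian perceptron models}

\paragraph{The Model} We return to Theorem~\ref{thm:main}. The perceptron is $g(z)=\one\{z\ge0\}$, and the symmetric perceptron is $g(z)=\one\{|z|\le u\}$. The next two results hold for every $g$. The hypothesis of the first concerns only a scalar function, and describes the usual shape of a hard phase.

\begin{corollary}\label{cor:hard}
Suppose that $\Fix(\alpha)=\{Q_1<Q_2<Q_3\}$ and that $T_\alpha(Q)>Q$ on $(Q_2,Q_3)$. Then either $\Qe(\alpha)=Q_1$, or $\Qe(\alpha')>Q_3$ for every $\alpha'>\alpha$.
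\end{corollary}

In the first case no efficient algorithm improves on the AMP overlap $Q_1$ by any constant, except with vanishing probability. For sparse signals we need no assumption on the fixed points.

\begin{corollary}\label{cor:sparse}
For every $\ep\in(0,1)$ there is $\rho_0>0$ with the following property. Let $P_0=(1-\rho)\delta_0+\rho\,\delta_{1/\sqrt\rho}$ with $\rho<\rho_0$. Then for all $g$, $\tau>0$ and $\alpha>0$,
\[
\Qe(\alpha)>\ep\quad\Longrightarrow\quad \Qe\big((1+\ep)\alpha\big)>1-\ep .
\]
\end{corollary}

\appendix

\section{Auxiliary results: efficient conditional expectations}\label{app:aux}

In Appendices~\ref{app:aux}--\ref{app:graph} the estimator $A$ is fixed, and \emph{algorithm} means a reduction that may call $A$. We also fix a non-principal ultrafilter $\cU$ on the positive integers. Limits in $N$, the symbol $o(1)$ and convergence in probability are taken along $\cU$. We remove $\cU$ in Appendix~\ref{app:end}. Algorithms can sample Gaussians to polynomial precision with exponentially small error, which we ignore.

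\subsection{Definitions}

For a sequence of random variables $V=(V_N)$, let $\|V\|_\cU^2=\lim\E V_N^2$. The sequences of finite norm, modulo those of norm zero, form a Hilbert space, namely the ultraproduct of the $L^2$ spaces. We call $V$ \emph{tame} if it is a limit in this space of uniformly bounded sequences. An \emph{observation} $\cO$ is a sequence of random inputs.

\begin{definition}
Let $\cE(\cO)$ be the closure of the set of sequences $\E[B(\cO)\mid\cO]$, where $B$ is an algorithm whose output is a real number bounded by a constant. We represent elements of $\cE(\cO)$ by functions of $\cO$, and write $\widehat\E[V\mid\cO]$ for the orthogonal projection of $V$ onto $\cE(\cO)$.
\end{definition}

We use three simple facts.
\begin{itemize}
\item[(E1)] Independent repetitions compute $\E[B(\cO)\mid\cO]$ to any inverse polynomial accuracy. Hence $\cE(\cO)$ is a linear space of tame sequences. It contains every bounded continuous function of finitely many of its elements, and it is closed under multiplication by its bounded elements. The continuous functions need not be computable, since rational polynomials approximate them on compact sets.
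\item[(E2)] If $J$ is a uniform index independent of $(V,\cO)$, then $\widehat\E[V\mid\cO,J]=\widehat\E[V\mid\cO]$. This is because an algorithm can average over $J$.
\item[(E3)] Let $V$ be tame and orthogonal to $\cE(\cO)$. Let $F$ have finite norm, and suppose its truncations $F_t=(F\wedge t)\vee(-t)$ lie in $\cE(\cO)$. Then $\E[FV]\to0$. Indeed, $\E|F-F_t|\le\E F^2/t$, and $V$ is a limit of bounded sequences.
\end{itemize}

\subsection{Hints and independence}

We single out finitely many \emph{hidden vectors}. Each is a random $v\in\RR^M$ with $M=\Theta(N)$ and $\|v\|=O(\sqrt N)$, whose coordinate at a uniform index is tame. A \emph{hint} consists of an independent uniform index into each hidden vector, together with the coordinates at these indices. Reading a hint \emph{at precision $K$} means that the coordinates are rounded down to multiples of $2^{-K}$ and clipped to $[-K,K]$.

An \emph{observation with hints} consists of some data, independent of the hint indices, and of $K_N=\lfloor\log\log N\rfloor$ hints at precision $K_N$. We impose the following rule: \emph{each algorithm may read only the first $K$ hints, at precision $K$, for some constant $K$ depending on the algorithm.}

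Given such an observation $\cO$, define the \emph{estimate} $\hat v$ of a hidden vector by $\hat v_J=\widehat\E[v_J\mid\cO,J]$, where $J$ is uniform. It is the best approximation of $v$ in mean square by limits of outputs of algorithms. If $\E(\|v\|/\sqrt N-C)_+^2\to0$, we can and do choose $\hat v$ with $\|\hat v\|\le C\sqrt N$. Indeed, projecting onto this ball is efficient and does not increase the limiting error, and the best approximation is unique.

\begin{lemma}\label{lem:ind}
Let $\cO$ be an observation with hints. Let $H_1,\dots,H_p$ be coordinates of hidden vectors at independent uniform indices $J_1,\dots,J_p$, and let $\hat H_1,\dots,\hat H_p$ be the corresponding coordinates of the estimates. If $\tilde H_l\in\{H_l,\hat H_l\}$ for $l\ge2$, then
\[
(H_1-\hat H_1)\prod_{l\ge2}\tilde H_l
\]
is tame and orthogonal to $\cE(\cO,J_1,\dots,J_p)$. Consequently, so is $\prod_lH_l-\prod_l\hat H_l$.
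\end{lemma}

\begin{proof}
Let $\cO^+$ consist of $\cO$ and the pairs $(J_l,H_l)$ for $l\ge2$, which algorithms may read at constant precision. An algorithm that reads $K$ hints and these pairs can use the next $p-1$ hints in place of the pairs. This does not change the joint law of its output and $H_1$. Therefore
\[
\|\widehat\E[H_1\mid\cO^+,J_1]\|_\cU\le\|\hat H_1\|_\cU .
\]
Since $\cE(\cO,J_1)\subseteq\cE(\cO^+,J_1)$, the two projections coincide. So $H_1-\hat H_1$ is orthogonal to $\cE(\cO^+,J_1)$.

The indices are independent and all vectors have norm $O(\sqrt N)$. Changing one vector by $\delta\sqrt N$ in root mean square therefore changes a product of coordinates by $O(\delta)$ in $L^2$. Approximate the hidden vectors by their roundings, and the estimates by bounded outputs of algorithms, projected onto a ball. This shows that all the products are tame, and that $f\prod_{l\ge2}\tilde H_l\in\cE(\cO^+,J_1)$ for every bounded $f\in\cE(\cO,J_1,\dots,J_p)$. The first claim follows. The second follows by replacing one factor at a time.
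\end{proof}

The estimate accounts for the performance of every algorithm, instance by instance.

\begin{lemma}\label{lem:dom}
Let $v$ be a hidden vector, and let $u$ be the output of an algorithm on $\cO$, with $\|u\|\le\sqrt N$. Then $\ip{u,v-\hat v}/N\to0$ in $L^2$.
\end{lemma}

\begin{proof}
The second moment equals $(M/N)^2\,\E[F\cdot(v_J-\hat v_J)(v_{J'}-\hat v_{J'})]$, where $J,J'$ are independent uniform indices and $F=\E[u_Ju_{J'}\mid\cO,J,J']$. We have $\E F^2\le(N/M)^2$, and $F$ can be computed by repetition. Apply Lemma~\ref{lem:ind} and (E3).
\end{proof}

\subsection{A key lemma}

From now on, $H$ denotes either the constant $1$ or a coordinate of a hidden vector at a fresh uniform index $J$. For $v,w\in\RR^M$ and $z\in\mathbb C$, put
\[
e_z(v)=\exp\Big(\frac{z\ip{w,v}}{\sqrt N}-\frac{z^2\|v\|^2}{2N}\Big).
\]

\begin{lemma}\label{lem:probe}
Let $\cO$ be an observation with hints and $v$ a hidden vector. Let $w\sim N(0,I_M)$ be independent of $(\cO,J)$ and of the hidden vectors. For every $z\in\mathbb C$ and every bounded $f\in\cE(\cO,J,w)$,
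\[
\E[fHe_z(v)]=\E[f\hat He_z(\hat v)]+o(1).
\]
\end{lemma}

\begin{proof}
We have $\E_w|e_z(v)|^2=\exp(|z|^2\|v\|^2/N)=O(1)$, and the same holds for $\hat v$. So we may assume that $f$ is the mean output of an algorithm, with $|f|\le1$. In terms of the Hermite tensors,
\[
e_z(v)=\sum_{d\ge0}\frac{z^d}{d!\,N^{d/2}}\ip{\mathrm{He}_d(w),v^{\otimes d}}.
\]
The terms are orthogonal in $w$, and the $d$th has squared norm $(|z|^2\|v\|^2/N)^d/d!$. The tails are uniformly small, so it suffices to compare the terms of each fixed degree $d$.

Let $f_d=\E_w[f\,\mathrm{He}_d(w)]$. By Bessel's inequality, $\|f_d\|^2\le d!$. Let $J_1,\dots,J_d$ be independent uniform indices, and put $F=M^{d/2}f_d(J_1,\dots,J_d)$, so that $\E F^2\le d!$. An algorithm can compute $F$ to within $o(1)$ by sampling polynomially many vectors $w$. Hence the truncations of $F$ lie in $\cE(\cO,J,J_1,\dots,J_d)$. The difference of the two terms of degree $d$ is
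\[
\frac{z^d}{d!}\Big(\frac MN\Big)^{d/2}\,\E\Big[F\cdot\Big(H\prod_{l=1}^dv_{J_l}-\hat H\prod_{l=1}^d\hat v_{J_l}\Big)\Big].
\]
This tends to zero by Lemma~\ref{lem:ind} and (E3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Turning an estimator into a fixed point}

The hidden vectors are $\theta$ and $\xi=(\xi_a)_{a\le n}$. We ignore the event $\|\xi\|>2\sqrt n$, whose probability is exponentially small. Let $\cO$ consist of the $n$ samples and the hints. Let $m$ and $\hat\xi$ be the estimates of $\theta$ and $\xi$, and put
\[
Q_N=\|m\|^2/N\in[0,1],\qquad R_N=\|\hat\xi\|^2/n\in[0,4].
\]
We derive two relations between $Q_N$ and $R_N$, by erasing a row and then a column.

\subsection{Erasing a row}

\begin{lemma}\label{lem:row}
$R_N-\tau^2\Psi(Q_N)\to0$ in $L^2$.
\end{lemma}

\begin{proof}
Let $a$ be uniform on $[n]$. Let $\cO^a$ consist of $a$, the other $n-1$ samples and the hints. A superscript $a$ marks quantities defined from $\cO^a$ in place of $\cO$. Put $\omega=\ip{X_a,m^a}/\sqrt N$. The row $X_a$ is independent of $(\cO^a,J,\theta,\xi)$. Hence $\omega\sim N(0,Q_N^a)$ given $\cO^a$, and $\omega\in\cE(\cO^a,X_a)$.

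Let $f\in\cE(\cO^a,J,X_a)$ be bounded. Apply Lemma~\ref{lem:probe} with $v=\theta$, $w=X_a$ and $z=\mathrm it$, and use $\|\theta\|^2/N\to1$. This gives
\[
\E[fHe^{\mathrm itZ_a}]=\E\big[f\hat H^ae^{\mathrm it\omega-t^2(1-Q_N^a)/2}\big]+o(1).
\]
For a function $\varphi$, let $\bar\varphi$ be its mean under $N(\omega,1-Q_N^a)$. A bounded continuous $\varphi$ is a locally uniform limit of uniformly bounded trigonometric polynomials. Since $Z_a$ and $\omega$ are tight, we obtain $\E[fH\varphi(Z_a)]=\E[f\hat H^a\bar\varphi]+o(1)$ for all such $\varphi$.

We apply this to the bounded continuous functions
\[
p_y(z)=\PP(g(z+\tau\xi_0)=y)>0,\qquad s_y(z)=\E[\xi_0\one\{g(z+\tau\xi_0)=y\}].
\]
Outside an event of probability $o(1)$, neither $H$ nor a hint involves $\xi_a$. So we may integrate over $\xi_a$, and get
\begin{align}
\E[fH\one\{Y_a=y\}]&=\E[f\hat H^a\bar p_y]+o(1),\label{eq:r1}\\
\E[f\xi_a\one\{Y_a=y\}]&=\E[f\bar s_y]+o(1).\label{eq:r2}
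\end{align}
The functions $f\one\{Y_a=y\}$ span a dense subspace of $\cE(\cO,a,J)$, since an algorithm can be run with each possible value of the label.

\emph{The other estimates do not change.} Apply \eqref{eq:r1} with the constant $1$ in place of $H$, and with $f$ times a truncation of $\hat H^a$ in place of $f$. Removing the truncation by tameness, we find that $\E[f\hat H^a\one\{Y_a=y\}]$ also equals the right side of \eqref{eq:r1}. So $H-\hat H^a$ is orthogonal to $\cE(\cO,a,J)$, and (E2) gives $\hat H^a=\hat H$. Taking for $H$ a coordinate of $\theta$ and then of $\xi$, we conclude that
\begin{equation}\label{eq:stab}
Q_N^a-Q_N\to0\quad\text{and}\quad R_N^a-R_N\to0\quad\text{in probability.}
\end{equation}

\emph{The estimate of $\xi_a$.} Put $\zeta=\bar s_{Y_a}/\bar p_{Y_a}$, and let $\chi$ be a continuous, compactly supported function of $\omega$. Then $\chi\zeta$ is a bounded element of $\cE(\cO,a)$. By \eqref{eq:r1} with $H=1$ and \eqref{eq:r2}, the variable $\chi\cdot(\xi_a-\zeta)$ is orthogonal to $\cE(\cO,a)$. So is $\chi\cdot(\xi_a-\hat\xi_a)$. Their difference lies in $\cE(\cO,a)$, and therefore vanishes. Since $\omega$ is tight, $\hat\xi_a-\zeta\to0$ in probability.

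Let $h$ be continuous and $t>0$. By \eqref{eq:r1},
\[
\E\big[h(Q_N^a,R_N^a)(\hat\xi_a^2\wedge t)\big]
=\E\Big[h(Q_N^a,R_N^a)\sum_y\bar p_y\cdot\big((\bar s_y/\bar p_y)^2\wedge t\big)\Big]+o(1).
\]
Average the last sum over $\omega\sim N(0,Q_N^a)$. Without the truncation, the result is $\tau^2\Psi(Q_N^a)$ by definition. The truncation costs at most $3/t$, because a conditional mean of $\xi_0$ has fourth moment at most $3$. Let $t\to\infty$, and use tameness of $\hat\xi_a$, \eqref{eq:stab} and the fact that $a$ is uniform. We get
\[
\E[h(Q_N,R_N)R_N]=\E[h(Q_N,R_N)\,\tau^2\Psi(Q_N)]+o(1).
\]
The choice $h(Q,R)=R-\tau^2\Psi(Q)$ proves the lemma.
\end{proof}

\subsection{Erasing a column}

\begin{lemma}\label{lem:col}
$Q_N-\Phi(\alpha R_N/\tau^2)\to0$ in $L^2$.
\end{lemma}

\begin{proof}
Let $i$ be uniform on $[N]$, and let $x\in\RR^n$ be column $i$ of the design. Let $\cO^i$ consist of $i$, the labels, the other columns and the hints. A superscript $i$ marks quantities defined from $\cO^i$. Let $w\sim N(0,I_n)$ be independent of everything. We first show that, for every bounded measurable $f$ and every $t$ in the support of $P_0$,
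\begin{equation}\label{eq:c1}
\E[f(\cO^i,J,x)H\one\{\theta_i=t\}]=P_0(t)\,\E[f(\cO^i,J,w)He_{t/\tau}(\xi)]+o(1).
\end{equation}

Put $c=\theta_i/(\tau\sqrt N)$ and $v=\xi+cx$, so that $Y_a=g(\sum_{j\ne i}X_{aj}\theta_j/\sqrt N+\tau v_a)$. Both sides of \eqref{eq:c1} change by $o(1)$ if we replace $\xi$ by $v$ in the hints, in $H$ and in $e_{t/\tau}$. Indeed, $\E\|v-\xi\|^2=O(1)$, and the $K_N$ rounded hints change with probability $o(1)$. After this replacement, and outside the unlikely event that $H$ or a hint involves $\theta_i$, the triple $(\cO^i,J,H)$ is a function of $v$ and of variables independent of $(\theta_i,v,x)$.

Given $\theta_i$, the pairs $(v_a,x_a)$ are i.i.d.\ centered Gaussians with covariance $\Sigma_0$, where
\[
\Sigma_0=\begin{pmatrix}1+c^2&c\\ c&1\end{pmatrix},\qquad
\Sigma_1=\begin{pmatrix}1&c\\ c&1+c^2\end{pmatrix}.
\]
The Kullback--Leibler divergence between $N(0,\Sigma_0)$ and $N(0,\Sigma_1)$ is $c^4/2$, and $nc^4\to0$. Up to $o(1)$ in total variation, we may therefore take $v$ to be standard Gaussian and independent of $\theta_i$, with $x=cv+w$. Given $v$ and $\theta_i=t$, the density of $x$ relative to $N(0,I_n)$ is then $e_{t/\tau}(v)$. This proves \eqref{eq:c1}.

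Since $e_{t/\tau}(\xi)$ is bounded in $L^2$, \eqref{eq:c1} shows that an approximation of a bounded function at the input $w$ is also an approximation at the input $x$. So every bounded $f\in\cE(\cO^i,J,w)$ defines an element of $\cE(\cO,i,J)$. These elements are dense, as they include the mean outputs of all algorithms. For such $f$, Lemma~\ref{lem:probe} turns \eqref{eq:c1} into
\begin{equation}\label{eq:c2}
\E[f(\cO^i,J,x)H\one\{\theta_i=t\}]=P_0(t)\,\E\big[f(\cO^i,J,w)\hat H^ie^{tU(w)-t^2\lambda/2}\big]+o(1),
\end{equation}
where
\[
U(w)=\frac{\ip{w,\hat\xi^i}}{\tau\sqrt N},\qquad
\lambda=\frac{\|\hat\xi^i\|^2}{\tau^2N}=\frac{\alpha R_N^i}{\tau^2}+o(1).
\]

As in Lemma~\ref{lem:row}, replacing $H$ by $\hat H^i$ on the left of \eqref{eq:c2} leaves the right side unchanged. Summing over $t$ gives $\hat H^i=\hat H$. Hence $Q_N^i-Q_N$ and $R_N^i-R_N$ tend to zero in probability. Next define
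\[
\eta(U,\lambda)=\frac{\sum_tt\,P_0(t)e^{tU-t^2\lambda/2}}{\sum_tP_0(t)e^{tU-t^2\lambda/2}} .
\]
This function is bounded and continuous, so $\eta(U(w),\lambda)\in\cE(\cO^i,w)$. By \eqref{eq:c2} with $H=1$, the variable $\theta_i-\eta(U(x),\lambda)$ is orthogonal to $\cE(\cO,i)$. That is, $m_i=\eta(U(x),\lambda)$.

Under the weight on the right of \eqref{eq:c2}, $U(w)$ has law $N(\lambda t,\lambda)$ given $\cO^i$, and $\eta$ is the posterior mean in this scalar channel. Apply \eqref{eq:c2} to $f=h(Q_N^i,R_N^i)\eta^2$, with $h$ continuous, and sum over $t$. We get
\[
\E[h(Q_N,R_N)Q_N]=\E[h(Q_N,R_N)m_i^2]=\E[h(Q_N,R_N)\Phi(\alpha R_N/\tau^2)]+o(1).
\]
The choice $h(Q,R)=Q-\Phi(\alpha R/\tau^2)$ proves the lemma.
\end{proof}

\subsection{Removing the hints and the ultrafilter}\label{app:end}

By Lemmas~\ref{lem:row} and~\ref{lem:col}, $Q_N-T_\alpha(Q_N)\to0$ in probability. By compactness, the distance from $Q_N$ to $\Fix(\alpha)$ tends to zero in probability. By Lemma~\ref{lem:dom}, a non-zero output $u$ of any algorithm satisfies
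\begin{equation}\label{eq:ov}
\sqrt{\ov(u)}=\frac{|\ip{u,m}|}{\|u\|\sqrt N}+o(1)\quad\text{in probability.}
\end{equation}
In particular $\ov(A)\le Q_N+o(1)$. Therefore $Q_N\ge\lceil\ov(A)-\ep\rceil_\alpha-o(1)$ with probability $1-o(1)$.

Choose an algorithm $B$ for which $\lim\E\|B-m\|^2/N$ is sufficiently small in terms of $\ep$. By \eqref{eq:ov}, $\sqrt{\ov(B)}\ge\sqrt{Q_N}-2\|B-m\|/\sqrt N-o(1)$. So, for a set of $N$ that belongs to $\cU$,
\begin{equation}\label{eq:good}
\PP\big(\ov(B)\ge\lceil\ov(A)-\ep\rceil_\alpha-\ep/2\big)\ge1-\ep/2 .
\end{equation}
The algorithm $B$ reads only a constant number of bits of hidden coordinates. We can sample the hint indices ourselves and run $B$ on all possible values of these bits. This gives a \emph{list algorithm}: it uses no hints, and outputs a list of bounded length that contains the output of $B$.

Call a list algorithm \emph{good at $N$} if \eqref{eq:good} holds for the best vector in its list. We have shown that every non-principal ultrafilter contains the good set of some list algorithm. It follows that finitely many good sets cover all large $N$. Otherwise their complements, together with the cofinite sets, would extend to a non-principal ultrafilter containing no good set. Merging these finitely many lists gives one list algorithm that is good at all large $N$.

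It remains to select from the list, and limits are now ordinary limits. Since $g$ is not almost everywhere constant, there are $y$ and $d\ge1$ with
\[
b=\E\big[\one\{g(\sqrt{1+\tau^2}\,G)=y\}\,\mathrm{He}_d(G)\big]\ne0 .
\]
For a unit vector $u$ and a fresh sample $(X,Y)$, the Hermite expansion and $\|\theta\|^2/N\to1$ give
\[
\big|\E[\one\{Y=y\}\mathrm{He}_d(\ip{X,u})\mid u,\theta]\big|=|b|\Big(\frac{\ov(u)}{1+\tau^2}\Big)^{d/2}+o(1).
\]
The $\lceil\log N\rceil$ extra samples estimate this quantity to within $o(1)$, in probability, for each normalized vector of the list. Let $A^*$ be the vector with the largest estimate. Its overlap is within $o(1)$ of the best in the list, and the theorem follows.\qed

\section{Proof of Theorem \ref{thm:graph}: Sparse graphs}\label{app:graph}

The hidden vectors are $(\one\{\sigma_j=s\})_{j\le N}$ for $s\in\Omega$. Let $\cO$ consist of the constraints and the hints. The estimates form vectors $\mu_j\in\RR^\Omega$, which we may project onto $\Delta_\Omega$. Let $\pi_N$ be the empirical law of $\mu_1,\dots,\mu_N$.

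Let $i$ be uniform. Let $\cO^i$ consist of $i$, the hints and the constraints not containing $i$, and define $\mu^i_j$ and $\pi_N^i$ from $\cO^i$. The \emph{star} is the list of constraints containing $i$, in random order. We describe its $b$th entry by a label $y_b$, the position $l_b$ of $i$, and the tuple $\mathbf J_b$ of other indices. Let $\mathfrak m$ be the finite measure on stars that gives mass $1/c!$ to each sequence $(y_b,l_b)_{b\le c}$, for $c\ge0$, and draws the $\mathbf J_b$ independently and uniformly from $[N]^{r-1}$.

Put $\lambda(s)=\sum_{y,l}\psi_{y,l}(s,P_0,\dots,P_0)$. Given $\sigma$, the star is a Poisson process with total mass $\lambda(\sigma_i)+o(1)$, by the law of large numbers. Outside an event of probability $o(1)$, neither $(\cO^i,H)$ nor any $\sigma_{\mathbf J_b}$ involves $\sigma_i$. For bounded $f$, it follows that
\[
\E[fH\one\{\sigma_i=s\}]=P_0(s)e^{-\lambda(s)}\,\E\int fH\prod_b\psi_{y_b,l_b}(s,\sigma_{\mathbf J_b})\,d\mathfrak m+o(1),
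\]
where we identify a spin with its point mass. The contribution of long stars is uniformly small.

Call a bounded $f$ \emph{admissible} if, for each fixed $(y_b,l_b)_{b\le c}$, it lies in $\cE(\cO^i,J,\mathbf J_1,\dots,\mathbf J_c)$ for uniform indices. For each $c$ the density above is bounded. So admissible functions lie in $\cE(\cO,i,J)$, and they are dense there. The product above is a linear combination of products of hidden coordinates at independent indices. For admissible $f$, Lemma~\ref{lem:ind} therefore gives
\begin{equation}\label{eq:star}
\E[fH\one\{\sigma_i=s\}]=\E\int f\hat H^i\cZ_s\,d\mathfrak m+o(1),\qquad
\cZ_s=P_0(s)e^{-\lambda(s)}\prod_b\psi_{y_b,l_b}(s,\mu^i_{\mathbf J_b}).
\end{equation}
As before, replacing $H$ by $\hat H^i$ on the left leaves the right side unchanged. Hence $\mu_J^i-\mu_J\to0$, and the Wasserstein distance between $\pi_N^i$ and $\pi_N$ tends to zero in probability.

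Let $\cZ=\sum_s\cZ_s$ and $\beta(s)=\cZ_s/\cZ$, with $\beta=P_0$ if $\cZ=0$. Applying \eqref{eq:star} to a continuous cutoff of $\cZ$ gives $\PP(\cZ\le\delta)=O(\delta)+o(1)$. So $\beta(s)$ is approximated, on both sides of \eqref{eq:star}, by the admissible functions $\cZ_s/\max(\cZ,\delta)$. We may therefore use continuous functions of $\beta$ in \eqref{eq:star}. This shows that $\one\{\sigma_i=s\}-\beta(s)$ is orthogonal to $\cE(\cO,i)$. That is, $\mu_i=\beta$.

For continuous $\varphi$ on $\Delta_\Omega$, the definition of $T$ gives $(T\pi_N^i)(\varphi)=\int\cZ\varphi(\beta)\,d\mathfrak m$, except that $\lambda(s)$ is evaluated at the barycenter of $\pi_N^i$ in place of $P_0$. That barycenter tends to $P_0$, by Lemma~\ref{lem:dom} with $u=(1,\dots,1)$. The same formula shows that $T$ is weakly continuous, since $\cZ\varphi(\beta)$ is continuous even where $\cZ=0$. A continuous function $h$ of $\pi_N^i$ is uniformly approximated by functions of finitely many moments, so it is admissible. By \eqref{eq:star},
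\[
\E[h(\pi_N)\,\pi_N(\varphi)]=\E[h(\pi_N^i)\varphi(\beta)]+o(1)=\E[h(\pi_N)\,(T\pi_N)(\varphi)]+o(1).
\]
Take $h(\pi)=\pi(\varphi)-(T\pi)(\varphi)$, and let $\varphi$ range over a countable dense set. By compactness, the distance from $\pi_N$ to the set of fixed points of $T$ tends to zero in probability.

By Lemma~\ref{lem:dom}, the output $u\in\Omega^N$ of any algorithm satisfies
\[
\agr(u)=\frac1N\sum_j\mu_j(u_j)+o(1)\le\acc(\pi_N)+o(1).
\]
In particular, $\acc(\pi_N)\ge\lceil\agr(A)-\ep\rceil_T-o(1)$ with probability $1-o(1)$. An algorithm that approximates each $\mu_j$ and outputs its largest coordinate has agreement arbitrarily close to $\acc(\pi_N)$. Enumerating the hints and merging finitely many lists, as in Appendix~\ref{app:end}, completes the proof.\qed

\section{Applications: the Proofs}

\subsection{Proof of Theorem \ref{thm:gt}}

Limits in this appendix are ordinary limits. Put $L=\log(N/k)=\Theta(\log N)$ and $M=\lfloor\ep kL/5\rfloor$. Let $\mu$ be the law of a test, viewed as a subset of $[N]$. Note that $\nu\to\log(1/q)$.

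A healthy individual avoids all negative tests among $t$ tests with probability at most $e^{-q\nu t/k}$. If $n\ge C_0kL$ for a large constant $C_0$, discarding the members of negative tests leaves $S$ and $o(k)$ others with high probability. We may thus assume $n\le C_0kL$. Fix $c_1>0$ with $q\nu M/k\ge c_1L$, and a constant $\eta>0$ that is small in terms of $\ep$ and $q$. Call a set \emph{good} if it has at most $ke^{c_1L/2}$ elements and contains at least $(1-\eta)k$ infected individuals.

\paragraph{Step 1: One good candidate is enough.} Suppose that we produce polynomially many sets from $n+3M$ tests, and that one of them is good. Use $M$ fresh tests to remove from every set the members of negative tests. With high probability, the good set is then within $(\eta+o(1))k$ of $S$. Discard all sets with more than $2k$ elements.

For a remaining set $S'$, the outcome it predicts for a fresh test is wrong with probability
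\[
q\big(1-(1-\nu/k)^{|S'\setminus S|}\big)+(1-\nu/k)^{|S'|}\big(1-(1-\nu/k)^{|S\setminus S'|}\big)=\Theta(|S'\triangle S|/k).
\]
Since $M\gg\log N$, the last $M$ tests estimate all these probabilities to within $o(1)$. The set with the fewest errors is within $O(\eta)k\le\ep k$ of $S$.

\paragraph{Step 2: All infected individuals have the same chance of being found.} Fix $S$. Let $\cP$ be a Poisson process of tests with intensity $\lambda=(n+2M)\mu$. With high probability it can be formed from $n+3M$ tests. Given any multiset of labelled tests, we run the following procedure. Keep each test with probability $p=(n+M)/(n+2M)$. Relabel the individuals uniformly at random, run $A$ on $n$ of the kept tests in random order, and undo the relabelling. If fewer than $n$ tests were kept, output $\emptyset$.

Let $f_i$ be the probability that $i$ is in the output, as a function of the multiset. Let $\bar f=k^{-1}\sum_{i\in S}f_i(\cP)$ and $\beta=\gamma\ep/4$. If the conditional probability of finding $\gamma k$ infected individuals is at least $\ep/4$, then $\bar f\ge\beta$. Hence
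\begin{equation}\label{eq:g1}
\PP(\bar f\ge\beta)\ge\PP(|A\cap S|\ge\gamma k)-\ep/4-o(1).
\end{equation}

Let $D_xf$ be the change in $f$ when the test $x$ is added. For a function of a Poisson process with chaos components $f^{(d)}$, we have
\[
\operatorname{Var}f\le\sum_x\lambda(x)\,\E(D_xf)^2=\sum_dd\,\E(f^{(d)})^2
\]
by \cite[Chapter 18]{LP}. Our $f_i$ is the conditional mean, given $\cP$, of a $[0,1]$-valued function of the thinned process. This conditioning multiplies the squared norm of the $d$th chaos by $p^d$, as one checks on products $\prod_x(1+u(x))$, where it replaces $u$ by $pu$. Therefore $\sum_x\lambda(x)\E(D_xf_i)^2\le\sup_ddp^d\le1/(1-p)=O(1)$.

Let $E_j$ denote conditional expectation given the tests not containing $j$. These operators commute. Under $\mu$, the event $|x\cap S|>\log N$ has probability $N^{-\omega(1)}$. So, for $i\in S$,
\[
\sum_{j\in S}\E(f_i-E_jf_i)^2\le\sum_x\lambda(x)\,|x\cap S|\,\E(D_xf_i)^2=O(\log N).
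\]
By symmetry, $\|f_i-E_jf_i\|_2=o(1)$ uniformly over distinct $i,j\in S$.

Put $\phi_i=E_if_i$. Exchanging $i$ and $j$ shows that $E_iE_jf_i=E_iE_jf_j$, so $\|\phi_i-\phi_j\|_2=o(1)$. Moreover,
\[
|\E[(f_i-\phi_i)(f_j-\phi_j)]|\le\|f_j-E_if_j\|_2=o(1).
\]
Together these give
\begin{equation}\label{eq:g2}
\|\phi_i-\bar f\|_2=o(1)\qquad(i\in S).
\end{equation}

\paragraph{Step 3: Resampling finds almost all infected individuals.} Let $\Delta=(n+2M)\nu/k=\Theta(L)$, and let $\delta>0$ be a small constant chosen in Step 4. For each individual $i$, perturb $\cP$ as follows. Delete each test containing $i$ with probability $\delta$. Then add tests $x_1\cup\{i\},\dots,x_c\cup\{i\}$, all labelled positive. Let $F_i(x_1,\dots,x_c)$ be the mean of $f_i$ on the result, given $\cP$. Let $W_i$ be the mean of $F_i$ when $c$ is Poisson with mean $\delta\Delta$ and the $x_b$ are i.i.d.\ from $\mu$.

We use reverse hypercontractivity \cite{MOS} in the following form. Let $\omega'$ be obtained from a sample $\omega$ of a finite product measure by resampling each coordinate independently with probability $\delta$. Then all $[0,1]$-valued $f,h$ satisfy
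\[
\E[h(\omega)f(\omega')]\ge\|h\|_{\delta/2}\|f\|_{\delta/2}\ge(\E h\,\E f)^{2/\delta}.
\]
By the binomial approximation, the same holds for a Poisson process in which points are deleted with probability $\delta$ and fresh points are added with $\delta$ times the intensity.

For $i\in S$, the perturbation defining $W_i$ is exactly this resampling of the tests containing $i$. Condition on the other tests, and take $h=\one\{W_i<w\}$ for a constant $w>0$. The inequality gives $\phi_i\,E_i\one\{W_i<w\}\le w^{\delta/2}$. By \eqref{eq:g2},
\[
\PP(W_i<w,\ \bar f\ge\beta)\le2w^{\delta/2}/\beta+o(1).
\]
Choose $w$ so that $2w^{\delta/2}/\beta\le\eta\ep/4$. By repeated runs, we compute a set $S_0$ that with high probability contains every $i$ with $W_i\ge w$ and no $i$ with $W_i<w/2$. Markov's inequality and \eqref{eq:g1} give
\begin{equation}\label{eq:g3}
\PP\big(|S_0\cap S|\ge(1-\eta)k\big)\ge\PP(|A\cap S|\ge\gamma k)-\ep/2-o(1).
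\end{equation}

\paragraph{Step 4: The size of $S_0$.} For healthy $i$, the added tests may be mislabelled, and we have no guarantee for $A$ on such inputs. We compare them with correctly labelled tests. Let $\mu_*(x)=\mu(x)|x\cap S|/\nu$, which is a probability law on tests meeting $S$. Put $\Lambda=4/\eta$, and choose $C_1$ so that a Poisson variable with mean $\Delta$ exceeds $C_1\log N$ with probability at most $1/N$. Call $\cP$ \emph{regular} if
\begin{equation}\label{eq:reg}
\mu^{\otimes c}(F_i)\le\Lambda^c\mu_*^{\otimes c}(F_i)+1/N\qquad\text{for all }i\notin S\text{ and }c\le C_1\log N .
\end{equation}

If $\cP$ is regular, then $W_i\le e^{\Lambda\delta\Delta}V_i+2/N$ for $i\notin S$. Here $V_i$ is defined like $W_i$, but with $c$ of mean $\Lambda\delta\Delta$ and with the $x_b$ drawn from $\mu_*$. In this perturbation all labels are correct. Its effect on the law of $\cP$ is to multiply the intensity of each test $x\ni i$ by
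\[
\varrho(x)=1-\delta+\Lambda\delta|x\cap S|/\nu .
\]
The likelihood ratio $\ell$ of the perturbed process to the original one therefore satisfies
\[
\E\ell^{1/\delta}=\exp\Big(\Delta\,\mu\big(\varrho^{1/\delta}-1-(\varrho-1)/\delta\big)\Big)
\le\exp\big(\Delta\,\mu(e^{\Lambda|x\cap S|/\nu})\big)\le e^{C(\Lambda)\Delta}.
\]
By symmetry, $\E f_i\le kN^{o(1)}/(N-k)=e^{-L+o(L)}$ for $i\notin S$. H\"older's inequality gives $\E V_i\le e^{C(\Lambda)\delta\Delta}(\E f_i)^{1-\delta}$. Hence
\[
e^{\Lambda\delta\Delta}\sum_{i\notin S}\E V_i\le k\,e^{C'\delta L+o(L)},
\]
where $C'$ does not depend on $\delta$. Choose $\delta$ with $C'\delta\le c_1/4$. By Markov's inequality, the probability that $\cP$ is regular and $|S_0|>ke^{c_1L/2}$ is $o(1)$.

\paragraph{Step 5: An irregular instance reveals a good set.} Suppose that \eqref{eq:reg} fails for some $i$ and $c$. Let $G_b$ be the mean of $F_i$ when the first $b$ arguments are drawn from $\mu_*$ and the rest from $\mu$. Then
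\[
\sum_{b=1}^c\Lambda^{b-1}(G_{b-1}-\Lambda G_b)=G_0-\Lambda^cG_c>1/N .
\]
So $G_{b-1}-\Lambda G_b\ge2N^{-C_2}$ for some $b$, where $C_2$ is a constant. For a prefix $z=(x_1,\dots,x_{b-1})$, let $h_z(x)\in[0,1]$ be the mean of $F_i(z,x,x_{b+1},\dots,x_c)$ over the last $c-b$ arguments, drawn from $\mu$. With probability at least $N^{-C_2}$ over $z\sim\mu_*^{\otimes(b-1)}$,
\begin{equation}\label{eq:tilt}
\mu(h_z)-\Lambda\mu_*(h_z)\ge N^{-C_2}.
\end{equation}
The density of $\mu_*^{\otimes(b-1)}$ relative to $\mu^{\otimes(b-1)}$ has second moment $e^{O(c)}=N^{O(1)}$. By Cauchy--Schwarz, \eqref{eq:tilt} also holds with probability at least $N^{-C_3}$ over $z\sim\mu^{\otimes(b-1)}$, for a constant $C_3$. We can sample from this law without knowing $S$.

Fix such a $z$. Let $\tilde\mu$ be the probability law proportional to $h_z\mu$, and put $t_j=\tilde\mu(j\in x)$. By \eqref{eq:tilt},
\[
\sum_{j\in S}t_j=\nu\,\frac{\mu_*(h_z)}{\mu(h_z)}\le\frac\nu\Lambda .
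\]
So at most $\eta k$ infected individuals have $t_j>\nu/(4k)$. On the other hand, $\mu$ is a product measure, and so
\[
\sum_j\operatorname{D}\big(\mathrm{Ber}(t_j)\,\|\,\mathrm{Ber}(\nu/k)\big)\le\operatorname{D}(\tilde\mu\,\|\,\mu)\le\log\frac1{\mu(h_z)}\le C_2\log N .
\]
Each $j$ with $t_j\le\nu/(2k)$ contributes at least $\nu/(8k)$ to the left side. There are therefore $O(k\log N)$ such $j$. Since $\mu(h_z)\ge N^{-C_2}$, polynomially many runs estimate every $t_j$ to within $\nu/(8k)$. The individuals whose estimate is at most $3\nu/(8k)$ then form a good set.

\paragraph{Conclusion.} The reduction computes $S_0$. It also computes the set of Step 5 for every $i$, all $b\le c\le C_1\log N$ and $N^{C_3+1}$ random prefixes. If $\cP$ is irregular, one of these latter sets is good with high probability. By \eqref{eq:g3} and Step 4, some candidate is thus good with probability at least $\PP(|A\cap S|\ge\gamma k)-\ep/2-o(1)$. Step 1 completes the proof.\qed

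\subsection{Proofs of Corollaries \ref{cor:hard} and \ref{cor:sparse}}

Samples can be discarded, so $\Qe$ is non-decreasing. We use Corollary~\ref{cor:fix} and Lemma~\ref{lem:scalar} throughout.

\begin{proof}[Proof of Corollary \ref{cor:hard}]
If $\Qe(\alpha)\ne Q_1$, then $\Qe(\alpha)\ge Q_2>0$. For $\alpha'>\alpha$ and $Q\in[Q_2,Q_3]$, we have $T_{\alpha'}(Q)>T_\alpha(Q)\ge Q$. So $T_{\alpha'}$ has no fixed point in $[Q_2,Q_3]$. Since $\Qe(\alpha')\ge Q_2$ is a fixed point of $T_{\alpha'}$, it exceeds $Q_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
For this prior, $\Phi(\lambda)$ is the mean posterior probability of the event $\theta_0\ne0$, given that this event occurs. On that event, the posterior log-odds equal
\[
\log\frac\rho{1-\rho}+\frac\lambda{2\rho}+\sqrt{\frac\lambda\rho}\,G .
\]
Put $\lambda_\rho=2\rho\log(1/\rho)$. As $\rho\to0$, it follows that $\Phi(t\lambda_\rho)$ tends to $0$ for $t<1$ and to $1$ for $t>1$, as also observed in \cite{RXZ2}. Choose $\rho_0$ so that, for $\rho<\rho_0$,
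\[
\Phi\big(\lambda_\rho/\sqrt{1+\ep}\big)\le\ep\qquad\text{and}\qquad\Phi\big(\lambda_\rho\sqrt{1+\ep}\big)>1-\ep .
\]
Let $Q=\Qe(\alpha)>\ep$ and $Q'=\Qe((1+\ep)\alpha)\ge Q$. From $Q=\Phi(\alpha\Psi(Q))$ we get $\alpha\Psi(Q)\ge\lambda_\rho/\sqrt{1+\ep}$. Therefore $Q'=\Phi((1+\ep)\alpha\Psi(Q'))\ge\Phi(\lambda_\rho\sqrt{1+\ep})>1-\ep$.
\end{proof}

\section{Remaining proofs}

\begin{proof}[Proof of Corollary \ref{cor:fix}]
Let $Q=\Qe(\alpha)$ and $\ep>0$. Some efficient estimator has overlap at least $Q-\ep$ with probability at least $p>0$, for infinitely many $N$. Apply Theorem~\ref{thm:main} with accuracy $\min(\ep,p/2)$. The resulting estimator is efficient, and its sample size is still $(\alpha+o(1))N$. It shows that $Q\ge\lceil Q-2\ep\rceil_\alpha-\ep$. So $\Fix(\alpha)$ meets $[Q-2\ep,Q+\ep]$ for every $\ep>0$. Since $\Fix(\alpha)$ is closed, it contains $Q$.
\end{proof}

\begin{lemma}\label{lem:scalar}
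The function $\Phi$ is continuous and strictly increasing, with values in $[0,1]$. The function $\Psi$ is continuous and non-decreasing on $[0,1]$, and positive on $(0,1]$.
\end{lemma}

\begin{proof}
The claims about $\Phi$ are standard properties of the scalar Gaussian channel \cite{GWSV}. In the notation of Lemma~\ref{lem:row}, $\tau^2\Psi(Q)=\E\sum_y\bar s_y^2/\bar p_y$, where bars denote means under $N(\omega,1-Q)$ and $\omega=\sqrt Q\,G$. The integrand is continuous in $Q$. It is uniformly integrable, by the fourth moment bound used in that lemma. So $\Psi$ is continuous.

Let $B$ be a Brownian motion independent of $\xi_0$, and put $Y=g(B_1+\tau\xi_0)$. By the Markov property, $\tau^2\Psi(Q)$ is the second moment of the martingale $\E[\xi_0\mid(B_t)_{t\le Q},Y]$. So $\Psi$ is non-decreasing.

Finally, Gaussian integration by parts gives $\bar s_y=\tau\,\partial_\omega\bar p_y$. The function $\bar p_y$ is a Gaussian smoothing of an indicator that is not almost everywhere constant, so it is not constant in $\omega$. For $Q>0$ the variable $\omega$ has full support, and hence $\Psi(Q)>0$.
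\end{proof}

\end{document}
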